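\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{fullpage}
\usepackage{enumerate}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem*{thm*}{Theorem}
\newtheorem{alphathm}{Theorem}
\renewcommand{\thealphathm}{\Alph{alphathm}}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{nota}[thm]{Notation}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Tr}{Tr}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\Mi}{M_\infty}
\newcommand{\Vsp}{V_{\mathrm{sp}}}
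\newcommand{\Ves}{V_{\mathrm{es}}}
\newcommand{\ang}[1]{\langle #1\rangle}
\newcommand{\be}{\begin{enumerate}[(1)]}
\newcommand{\ee}{\end{enumerate}}

\begin{document}

\title{Classification of free product C$^*$-algebras associated to graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that the free graph algebra $\cS(\Gamma,\mu)$ of a countable connected weighted graph with at least two edges is classified by its scaled ordered $K_0$-group, and that every isomorphism of this invariant lifts. The algebra need not be simple or unital, and the graph need not be locally finite. When the algebra is simple, it does not depend on the edges of the graph. The proof combines Shlyakhtenko's semicircular absorption theorem with a reflection operation on the weights. We then turn the invariant into numerical data, and classify the C$^*$-algebras that Guionnet, Jones, and Shlyakhtenko's construction associates to planar algebras.
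\end{abstract}

\section{Introduction}

Weighted graphs play a central role in the work of Guionnet, Jones, and Shlyakhtenko (GJS) on planar algebras \cite{GJS10,GJS11}. Given a graph $\Gamma$ with vertex set $V$ and a weighting $\mu:V\to\R_{>0}$, one attaches to each vertex $v$ a projection $p_v$ of trace $\mu(v)$, and to each edge $e$ an operator-valued semicircular element $X_e$. Hartglass identified the von Neumann algebra generated by these elements \cite{Har13}. The C$^*$-algebra that they generate is the free graph algebra $\cS(\Gamma,\mu)$ of Hartglass and Penneys \cite{HP17,HP14}, and its structure for a general weighting was worked out in \cite{Har17}. To state that result, let $n_{v,w}$ be the number of edges joining $v$ and $w$, with loops counted once, and put
$$
N(v)=\sum_{w}n_{v,w}\,\mu(w),\qquad V_<=\{v:\mu(v)<N(v)\},\qquad V_\geq=V\setminus V_<.
$$
We write $\Z W$ for the free abelian group on a set $W$.

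\begin{thm*}[{\cite[Theorem A]{Har17}}]
Let $\Gamma$ be finite and connected with at least two edges, and let $I$ be the closed ideal generated by the $X_e$. Then $I$ is simple, with a unique tracial state and stable rank one, and $\cS(\Gamma,\mu)/I\cong\C^{V_\geq}$. Moreover $K_1(I)=0$ and $K_0(I)=\Z V_<$, and a nonzero class in $K_0(I)$ is positive exactly when its trace is positive.
\end{thm*}

This leaves open which of these algebras are isomorphic. For one vertex with $n$ loops, $\cS(\Gamma,\mu)$ is the algebra $Q_n$ generated by $n$ free semicircular elements, and even that case was settled only recently. Building on OpenAI's proof that the free group factors are isomorphic \cite{OAI26}, Shlyakhtenko showed that $Q_2\cong Q_3\cong\dots\cong Q_\infty$, and that many reduced free products absorb $Q_\infty$ freely \cite{Shl26}. Elliott, Li, and Niu \cite{ELN26}, extending work of Hirshberg and Phillips \cite{HiP26}, then classified the $Q_\infty$-absorbing tracial free products of nuclear UCT algebras, together with the unital algebras Morita equivalent to them. Those algebras are simple and unital, and the free products are taken over the scalars. A free graph algebra is amalgamated over $c_0(V)$, and in general it is neither simple nor unital.

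We solve the isomorphism problem for free graph algebras. Recall that the scale of $K_0(A)$ is the set of classes of projections in $A$.

\begin{alphathm}\label{thm:A}
Let $(\Gamma,\mu)$ and $(\Gamma',\mu')$ be countable connected weighted graphs, each with at least two edges. Every isomorphism of scaled ordered groups
$$
K_0(\cS(\Gamma',\mu'))\to K_0(\cS(\Gamma,\mu))
$$
is induced by a $*$-isomorphism $\cS(\Gamma',\mu')\to\cS(\Gamma,\mu)$.
\end{alphathm}

The invariant is computed from the graph in Lemma \ref{lem:order}. The hypothesis on the edges cannot be dropped, since $Q_1\cong C[0,1]$ and $Q_2$ have the same invariant. A graph with one edge gives an explicit type I algebra, and a disconnected graph gives the direct sum over its components.

For a countable weighted set $W$, let $\Gamma_W$ be the graph on $W$ with infinitely many edges between any two vertices and infinitely many loops at each vertex.

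\begin{alphathm}\label{thm:B}
Let $(\Gamma,\mu)$ be as in Theorem \ref{thm:A}. The ideal $I$ is stably isomorphic to $\cS(\Gamma_{V_<},\mu)$. If $V_\geq$ is empty, there is a trace preserving isomorphism $\cS(\Gamma,\mu)\cong\cS(\Gamma_V,\mu)$ fixing every $p_v$. If $V$ is also finite, then $\cS(\Gamma,\mu)\cong(\C^V,\mu)*Q_\infty$.
\end{alphathm}

For locally finite graphs the invariant reduces to numerical data. Split $V_\geq$ into $V_>$ and $V_=$ according as $\mu(v)>N(v)$ or $\mu(v)=N(v)$. Let $H\subset\R$ be the image of $\mu:\Z V_<\to\R$, let $k\leq\infty$ be the rank of its kernel, and let $m=\sum_v\min\{\mu(v),N(v)\}\leq\infty$.

\begin{alphathm}\label{thm:C}
Suppose that the graphs in Theorem \ref{thm:A} are locally finite.
\be
\item The two algebras are stably isomorphic if and only if $k=k'$, $|V_>|=|V'_>|$, $|V_=|=|V'_=|$, and $H=\lambda H'$ for some $\lambda>0$.
\item If $V$ is infinite or $V_=$ is nonempty, they are isomorphic if and only if these conditions hold for some $\lambda$ with $m=\lambda m'$.
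\ee
\end{alphathm}

The remaining case is described in Remark \ref{rem:unit}. As an example, when $\Gamma$ is finite and $\mu$ is constant, the algebra remembers exactly the number of vertices and the number of leaves.

Finally, let $\cP_\bullet$ be a (sub)factor planar algebra with loop parameter $\delta>1$, and let $\cB(\cP_\bullet)$ be its GJS C$^*$-algebra. The quantum dimensions of the vertices of the principal graph span a subring $R(\cP_\bullet)$ of $\R$. Let $k(\cP_\bullet)$ be the rank of the group of integer linear relations among these dimensions.

\begin{alphathm}\label{thm:D}
The algebras $\cB(\cP_\bullet)$ and $\cB(\cP'_\bullet)$ are isomorphic if and only if they are stably isomorphic, and this happens if and only if $R(\cP_\bullet)=R(\cP'_\bullet)$ and $k(\cP_\bullet)=k(\cP'_\bullet)$.
\end{alphathm}

Section \ref{sec:free} sets up rules for adjoining edges to a C$^*$-algebra. Cutting circular elements and taking their polar parts in this way goes back to Voiculescu and Dykema \cite{VDN92,Dyk93}, and was applied to graphs in \cite{GJS11,Har13}. Section \ref{sec:reflect} classifies the ideal $I$. Shlyakhtenko's theorem, which we quote and do not reprove, is applied there to a single corner in order to add infinitely many edges. After that, a reflection exchanges a vertex of weight $t$ for one of weight $\Tr(P)-t$, where $P$ is a projection over the remaining vertices, and such reflections generate all the changes of basis that we need. Section \ref{sec:class} passes from $I$ to $\cS(\Gamma,\mu)$, and Section \ref{sec:app} contains the applications. Once Theorem \ref{thm:B} is known, the simple unital case of Theorem \ref{thm:A} also follows from \cite{ELN26}. Our proof does not use that paper.

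\section{The free graph algebra}\label{sec:free}

\subsection{Adjoining edges}

\begin{nota}
All C$^*$-algebras are separable and all free products are reduced. A \emph{traced algebra} is a C$^*$-algebra with an approximate unit of projections and a faithful, densely defined, lower semicontinuous trace $\Tr$. We extend $\Tr$ to $\Mi(A)=\bigcup_nM_n(A)$ without normalizing. Freeness in a corner $p\Mi(A)p$ refers to the state $\Tr/\Tr(p)$.

Until the end of Section \ref{sec:reflect}, inclusions and isomorphisms preserve $\Tr$. Inclusions need not be unital. An isomorphism is \emph{over $A$} if it is the identity on $A$. We identify $K_0(pAp)$ with $K_0(A)$ when $p$ is full. By \cite{Bro77}, an isomorphism between full corners gives a stable isomorphism with the same effect on $K_0$.
\end{nota}

\begin{defn}\label{defn:system}
Let $A\subset B$ be traced algebras and let $p,q\in\Mi(A)$ be projections. An \emph{edge of type $(p,q)$} is an element of $p\Mi(B)q$. A \emph{loop at $p$} is a self-adjoint element of $p\Mi(B)p$, and has type $(p,p)$. We call $p$ and $q$ the endpoints. A countable system $\cE$ of edges and loops is \emph{free over $A$} if
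\begin{equation}\label{eq:rec}
\Tr(y_0a_0y_1a_1\cdots y_na_n)=\sum_{j\geq1:\ y_j=y_0^*}\Tr(qa_0y_1\cdots y_{j-1}a_{j-1}q)\,\Tr(pa_jy_{j+1}\cdots y_na_np)
\end{equation}
for all $a_i\in\Mi(A)$ and $y_i\in\cE\cup\cE^*$, where $(p,q)$ is the type of $y_0$. The condition $y_j=y_0^*$ is an equality of letters: an edge is paired with its adjoint, and a loop with itself. We write $A[\cE]$ for the C$^*$-algebra generated by $A$ and the matrix entries of the members of $\cE$.
\end{defn}

Formula \eqref{eq:rec} determines the trace of every word. Since traces are faithful, $A[\cE]$ is determined over $A$ by the list of members of $\cE$ and their types. Every countable list occurs, as an $A$-valued semicircular system \cite{Shl99}. Indeed, if $A$ is unital and the endpoints lie in $M_n(A)$, one compresses circular and semicircular elements of $M_n(A)*Q_\infty$. The general case is an inductive limit of this one.

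Give $c_0(V)$ the trace $\Tr(p_v)=\mu(v)$. Then $\cS(\Gamma,\mu)=c_0(V)[\cE]$, where $\cE$ has a loop at $p_v$ for each loop of $\Gamma$ at $v$, and an edge of type $(p_v,p_w)$ for each edge joining distinct vertices $v$ and $w$. In the notation of \cite{Har17} these are the elements $(\mu(v)\mu(w))^{1/4}p_vX_ep_w$, and \eqref{eq:rec} is Lemma 2.6 there. This description allows vertices of infinite degree. Multiplying $\mu$ by a constant only rescales the trace.

\begin{lem}\label{lem:rules}
Suppose that the systems below have their endpoints in $\Mi(A)$.
\be
\item $\cE\sqcup\cF$ is free over $A$ if and only if $\cE$ is free over $A$ and $\cF$ is free over $A[\cE]$.
\item Let $e$ be a strictly convergent sum of orthogonal projections of $A$. If $\cE$ is free over $A$ and its endpoints lie in $\Mi(eAe)$, then $eA[\cE]e=(eAe)[\cE]$.
\item The following substitutions and their inverses preserve freeness over $A$ and the algebra generated.
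\begin{itemize}
\item Replace an edge by its adjoint, or use partial isometries in $\Mi(A)$ to move an edge or a loop to equivalent endpoints.
\item Replace an edge $c$ of type $(p_1+p_2,q)$ by the edges $p_1c$ and $p_2c$.
\item Replace an edge $c$ of type $(p,p)$ by the loops $\sqrt2\,\mathrm{Re}\,c$ and $\sqrt2\,\mathrm{Im}\,c$.
\end{itemize}
\item A family of loops at $p$ is free over $A$ if and only if, in the corner cut out by $p$, it is a free semicircular family of variance $\Tr(p)$ which is free from $p\Mi(A)p$.
\ee
\end{lem}

\begin{proof}
If $\cE\sqcup\cF$ is free and $y_0\in\cF$, then \eqref{eq:rec} remains valid when the $a_i$ are words in $\Mi(A)$ and $\cE\cup\cE^*$. By continuity it holds for $a_i\in\Mi(A[\cE])$. Conversely, the two conditions in (1) determine the trace of every word, so they force the distribution of a free system. For (2), each coefficient $a$ in a word can be replaced by $eae$. Statement (3) follows by substitution in \eqref{eq:rec}. For loops at $p$, \eqref{eq:rec} is the usual recursion for the mixed moments of a subalgebra and a semicircular family free from it, which gives (4).
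\end{proof}

In particular, edges of types $(p_1,q)$ and $(p_2,q)$ can be stacked into one edge of type $(p_1\oplus p_2,q)$.

\begin{lem}\label{lem:polar}
Let $c$ be an edge of type $(p,q)$, free over $A$, with $0<\Tr(q)\leq\Tr(p)$.
\be
\item The law of $c^*c$ in the corner cut out by $q$ has no atoms, and $C^*(q,c^*c)=C^*(q,s)$ for a loop $s$ at $q$ which is free over $A$.
\item If $\Tr(q)<\Tr(p)$, then $c^*c$ is invertible in that corner. Thus $c=u|c|$ with $u\in\Mi(A[c])$ and $u^*u=q$. The projection $f=uu^*\leq p$ is free from $p\Mi(A)p$.
\item Suppose in (2) that $A=A_0\oplus\C q$ and $p\in\Mi(A_0)$. Let $A_1$ be generated by $A$ and the entries of $u$. Then $s$ is free over $A_1$, and $A[c]=A_1[s]$.
\ee
\end{lem}

\begin{proof}
Put $R=p\Mi(A)p$ and $\tau=\Tr/\Tr(p)$. Iterating \eqref{eq:rec} gives, for $a_i\in R$,
$$
\tau(cc^*a_1\cdots cc^*a_n)=\sum_{\pi\in NC(n)}\Tr(q)^{|\pi|}\Tr(p)^{n-|\pi|}\,\tau_{K(\pi)}[a_1,\dots,a_n],
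$$
where $K(\pi)$ is the Kreweras complement. By \cite[Theorem 14.4]{NS06}, $cc^*$ is a free Poisson element which is free from $R$. The same computation shows that $c^*c$ is free Poisson and free from $q\Mi(A)q$. Its law has a density which is positive in the interior of the interval with endpoints $(\sqrt{\Tr(p)}\pm\sqrt{\Tr(q)})^2$, and this interval is its spectrum. An increasing homeomorphism of intervals carries this law to the semicircle law of variance $\Tr(q)$. With Lemma \ref{lem:rules}(4), this proves (1). Statement (2) follows, since $f$ is then a continuous function of $cc^*$.

For (3), we have $C^*(p,cc^*)=uC^*(q,s)u^*\oplus\C(p-f)$. Dykema's compression lemma \cite{Dyk99} (see also \cite[Lemma 2.17]{Har17}) says that if a tracial algebra $Z_1\oplus Z_2$ is free from $R$ and $f$ is the unit of $Z_1$, then $Z_1$ is free from $fC^*(R,f,Z_2)f$. So $usu^*$ is free from $fC^*(R,f)f$. Since $A=A_0\oplus\C q$, the algebra $qA_1q$ is generated by $u^*Ru$, and so equals $u^*C^*(R,f)u$. Hence $s$ is free from $qA_1q$, and Lemma \ref{lem:rules}(4) applies. Finally, $c=u|c|$ gives $A[c]=A_1[s]$.
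\end{proof}

\subsection{Saturation}

A countable set of projections in $\Mi(A)$ is \emph{full} if every projection in $\Mi(A)$ is subequivalent to a finite direct sum of its members. A free system over $A$ is \emph{saturated} if it has infinitely many edges of type $(p,q)$ for all $p$ and $q$ in some full set.

\begin{lem}\label{lem:sat}
Any two saturated systems generate algebras which are isomorphic over $A$. Denote this algebra by $A^\sharp$.
\be
\item $A[\cE]^\sharp\cong A^\sharp$ over $A$, for every free system $\cE$.
\item If $e=\sum e_i$ is as in Lemma \ref{lem:rules}(2) and $\{e_i\}$ is full, then $eA^\sharp e\cong(eAe)^\sharp$ over $eAe$. In particular, $pA^\sharp p\cong pAp*Q_\infty$ for a full projection $p\in A$.
\item Every nonzero projection of $A$ is full in $A^\sharp$.
\ee
\end{lem}

\begin{proof}
Let $\cE$ be saturated and let $\cE\sqcup\cF$ be free. Given a type $(p,q)$, choose direct sums $P$ and $Q$ of members of the full set with $p\precsim P$ and $q\precsim Q$. We can stack edges of $\cE$ into infinitely many edges of type $(P,Q)$, and split these to obtain infinitely many of type $(p,q)$, or infinitely many loops at $p$ if $q=p$. Using disjoint batches of edges, we can do this for all the members of $\cF$ at once. After this rewriting, $\cE$ and $\cE\sqcup\cF$ have the same list of types, so $A[\cE]\cong A[\cE\sqcup\cF]$ over $A$. If $\cF$ is also saturated, symmetry gives $A[\cE]\cong A[\cF]$.

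A full set for $A$ is full for $A[\cE]$, so (1) follows from Lemma \ref{lem:rules}(1). For (2), use the saturated system with endpoints $e_i$ and Lemma \ref{lem:rules}(2)--(4). For (3), let $p\neq0$ and $q$ be projections of $A$, and take $n\Tr(p)>\Tr(q)$. By the first paragraph, $A^\sharp$ has an edge of type $(p^{\oplus n},q)$, and Lemma \ref{lem:polar}(2) gives $q\precsim p^{\oplus n}$.
\end{proof}

Note that $c_0(W)^\sharp=\cS(\Gamma_W,\mu)$ for any countable weighted set $W$.

\subsection{Results that we will use}

From now on $\Gamma$ is countable and connected, with at least two edges. We write $\cS=\cS(\Gamma,\mu)$, and $I$ is the closed ideal generated by the edges and loops.

\begin{thm}[{\cite[Section 2]{Har17}}]\label{thm:Har}
The ideal $I$ is simple and contains $p_v$ for $v\in V_<$. The quotient $\cS/I$ is $c_0(V_\geq)$, with the images of the $p_\gamma$, $\gamma\in V_\geq$, as its minimal projections. Both $I$ and $\cS$ have stable rank one. The classes $[p_v]$ give identifications $K_0(\cS)=\Z V$ and $K_0(I)=\Z V_<$.
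\end{thm}

The passage from finite to countable graphs in \cite[Corollary 2.29]{Har17} does not need local finiteness. The algebras $\cS$ and $I$ are the inductive limits of their counterparts for finite connected subgraphs, and a vertex lies in $V_<$ exactly when it does so in all sufficiently large subgraphs.

No edge of $\Gamma$, and no loop, has both ends in $V_\geq$. Otherwise its ends would satisfy $\mu(v)\geq N(v)\geq\mu(w)\geq N(w)\geq\mu(v)$, and it would be the only edge.

\begin{thm}[{\cite[Theorem 5.2]{Shl26}}]\label{thm:Shl}
Let $A_1$ and $A_2$ be separable unital C$^*$-algebras with faithful tracial states, each containing a Haar unitary. Then there is a trace preserving isomorphism $A_1*A_2\cong A_1*A_2*Q_\infty$.
\end{thm}

For a positive element $a\in A\otimes\cK$, let $d(a)=\lim_n\Tr(a^{1/n})$. We call $d(a)$ the \emph{rank} of $a$ and of the Hilbert module $\overline{a\,\ell^2(A)}$.

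\begin{thm}\label{thm:Cu}
\mbox{}
\be
\item \cite[Theorems 2.8 and 3.1]{Rob25} If $A$ is unital with a faithful tracial state, then $A*Q_\infty$ has strict comparison: $d(a)<d(b)$ implies that $a$ is Cuntz subequivalent to $b$.
\item \cite[Theorem 3]{CEI08} Over a C$^*$-algebra of stable rank one, countably generated Hilbert modules with the same Cuntz class are isomorphic.
\ee
\end{thm}

\section{Reflections and the ideal $I$}\label{sec:reflect}

\subsection{Reflecting a vertex}

Let $A\neq0$ be a unital traced algebra and $W$ a countable weighted set. Denote the minimal projections of $c_0(W)$ by $q_w$, and define
$$
A\ang W=1_A\,(A\oplus c_0(W))^\sharp\,1_A .
$$
This corner is full by Lemma \ref{lem:sat}(3). So there is a natural map $K_0(A)\oplus\Z W\to K_0(A\ang W)$ with $w\mapsto[q_w]$, and we use the same symbol for an element and its image. If $p$ is a full projection in a traced algebra $B$, then Lemma \ref{lem:sat}(2) with $e=p+\sum q_w$ gives
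\begin{equation}\label{eq:base}
p\,(B\oplus c_0(W))^\sharp\,p\cong(pBp)\ang W\quad\text{over }pBp.
\end{equation}
Combining this with Lemma \ref{lem:sat}(1), we get
\begin{equation}\label{eq:stages}
A\ang{W_1\sqcup W_2}\cong A\ang{W_1}\ang{W_2}\quad\text{over }A.
\end{equation}
Both isomorphisms preserve the classes of the points, because they are compressions of isomorphisms which fix the projections $q_w$.

\begin{lem}\label{lem:reflect}
Let $P\in M_n(A)$ be a projection, and let $w$ and $w'$ be points with $\mu(w)+\mu(w')=\Tr(P)$. There is an isomorphism $A\ang{w'}\to A\ang w$ over $A$ which sends the class $w'$ to $[P]-w$.
\end{lem}

\begin{proof}
Let $c$ be an edge of type $(P,q_w)$, free over $A\oplus\C q_w$, and let $u$, $f$, $s$ and $A_1$ be as in Lemma \ref{lem:polar}. Using Lemma \ref{lem:sat}(1) twice,
$$
(A\oplus\C q_w)^\sharp\cong(A\oplus\C q_w)[c]^\sharp=A_1[s]^\sharp\cong A_1^\sharp\quad\text{over }A\oplus\C q_w .
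$$
The projection $1_A$ is full in $A_1$, and $1_AA_11_A$ is the algebra $A_f$ generated by $A$ and the entries of $f$. Hence $A\ang w\cong A_f^\sharp$ over $A$, with $w$ corresponding to $[f]$. In the same way $A\ang{w'}\cong A_{f'}^\sharp$.

The joint distribution of $f$ and $M_n(A)$ is determined by three facts: $f$ is a subprojection of $P$, it is free from $PM_n(A)P$, and it has trace $\mu(w)$. The projection $P-f$ has the same properties with trace $\mu(w')$. So $f'\mapsto P-f$ defines an isomorphism $A_{f'}\to A_f$ over $A$, and this extends to the saturations.
\end{proof}

\begin{cor}\label{cor:move}
Let $g\in K_0(A)$ and $\varepsilon=\pm1$, and suppose that $\mu(w')=\varepsilon\mu(w)+\Tr(g)>0$. There is an isomorphism $A\ang{w'}\to A\ang w$ over $A$ which sends $w'$ to $\varepsilon w+g$.
\end{cor}

\begin{proof}
For $\varepsilon=1$, write $g=[P]-[Q]$ with $\Tr(Q)>\mu(w)$, and reflect twice:
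$$
w+g=[P]-([Q]-w).
$$
For $\varepsilon=-1$, first reflect to $[Q]-w$, and then translate by $g-[Q]$.
\end{proof}

\subsection{Changing the basis}

Let $G$ be an abelian group with a homomorphism $\tau:G\to\R$, and let $G_0$ be a subgroup with $G/G_0$ free. A \emph{positive basis over $G_0$} is a family of elements on which $\tau$ is positive and whose images form a basis of $G/G_0$. A \emph{move} replaces one member $x$ by $\pm x+g$, where $g$ is in the subgroup generated by $G_0$ and the other members, and $\tau(\pm x+g)>0$.

\begin{lem}\label{lem:euclid}
If $G/G_0$ has finite rank, any two positive bases over $G_0$ are joined by finitely many moves.
\end{lem}

\begin{proof}
Let $(x_i)$ be the first basis, and let $y=g+\sum a_ix_i$, with $g\in G_0$, be a member of the second. The $a_i$ have greatest common divisor $1$. If some $a_i=\pm1$, replacing $x_i$ by $y$ is a move. Otherwise $0<|a_j|<|a_i|$ for some $i$ and $j$. At least two integers $l$ then satisfy $|a_i-la_j|<|a_i|$, and for one of them $\tau(x_j+lx_i)\neq0$. Replacing $x_j$ by $\pm(x_j+lx_i)$, with the appropriate sign, is a move which decreases $\sum|a_i|$. So finitely many moves bring $y$ into the first basis. Now replace $G_0$ by $G_0+\Z y$ and use induction on the rank.
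\end{proof}

\begin{cor}\label{cor:relative}
Let $F$ be a finite weighted set. Let $F'$ be a positive basis of $K_0(A)\oplus\Z F$ over $K_0(A)$ for the trace, weighted by the trace. There is an isomorphism $A\ang{F'}\to A\ang F$ over $A$ which sends the class of each point $y\in F'$ to $y$.
\end{cor}

\begin{proof}
By Lemma \ref{lem:euclid} it is enough to treat one move, at $w\in F$ say. By \eqref{eq:stages}, this is Corollary \ref{cor:move} for the algebra $A\ang{F\setminus\{w\}}$.
\end{proof}

\begin{thm}\label{thm:basis}
Let $W$ be a nonempty countable weighted set. Let $W'$ be a basis of $\Z W$ on which $\mu$ is positive, weighted by $\mu$. There is an isomorphism $c_0(W')^\sharp\otimes\cK\to c_0(W)^\sharp\otimes\cK$ which sends $[q_{w'}]$ to $w'\in\Z W$ for every $w'\in W'$.
\end{thm}

\begin{proof}
We may assume that $|W|\geq2$. Suppose first that $W'$ comes from $W$ by one move, at $w$. Let $p$ be the projection of another point, and put $A=p\,c_0(W\setminus\{w\})^\sharp p$. By Lemma \ref{lem:sat}(1) and \eqref{eq:base}, $p\,c_0(W)^\sharp p\cong A\ang w$, and likewise for $W'$. So Corollary \ref{cor:move} proves this case.

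In general, choose $w_0\in W'$ and a finite subset of $W$ whose span contains $w_0$. Extend $w_0$ to a basis of this span, and make that basis positive by adding multiples of $w_0$. By Lemma \ref{lem:euclid} and the case just treated, we may assume that $w_0\in W$.

Choose subgroups $\Z w_0=G_0\subset G_1\subset\cdots$ with union $\Z W$, such that $G_j$ is spanned by a finite subset of $W$ for odd $j$ and by a finite subset of $W'$ for even $j$. Each is a direct summand of the next. So there is a positive basis $W''$ of $\Z W$ which contains a basis of every $G_j$; again positivity is arranged by adding multiples of $w_0$. Comparing each of $W$ and $W'$ with $W''$, we reduce to the following situation: $W$ and $W'$ are increasing unions of finite sets $W_j$ and $W'_j$ with the same span, and $W_0=W'_0=\{w_0\}$.

Put $p=q_{w_0}$ and $F_j=W_j\setminus W_{j-1}$. Define $B_0=\C p$ and $B_j=(B_{j-1}\oplus c_0(F_j))^\sharp$, using saturated systems with endpoints $q_w$, $w\in W_j$. By Lemma \ref{lem:rules}(1), the union of these systems is free over $c_0(W)$, and it is saturated. Hence $p\,c_0(W)^\sharp p$ is the closure of the increasing union of the algebras $A_j=pB_jp$. By \eqref{eq:base}, $A_j\cong A_{j-1}\ang{F_j}$ over $A_{j-1}$. Define $F'_j$ and $A'_j$ in the same way.

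Suppose that $\theta_{j-1}:A'_{j-1}\to A_{j-1}$ is an isomorphism which sends the class of each $w'\in W'_{j-1}$ to $w'\in\Z W_{j-1}$. It extends to $A'_{j-1}\ang{F'_j}\to A_{j-1}\ang{F'_j}$. Composing with the isomorphism of Corollary \ref{cor:relative} gives an extension $\theta_j:A'_j\to A_j$ with the same property. Starting from $\theta_0=\mathrm{id}$, we obtain an isomorphism of full corners, as required.
\end{proof}

\subsection{The ideal $I$}

Two steps connect $I$ with the algebras of Theorem \ref{thm:basis}. The first finds a corner to which Theorem \ref{thm:Shl} applies.

\begin{lem}\label{lem:corner}
There is a vertex $v\in V_<$ with $p_v\cS p_v\cong p_v\cS p_v*Q_\infty$.
\end{lem}

\begin{proof}
Choose two edges $e_1$ and $e_2$ of $\Gamma$ with a common vertex. Among their ends choose $v$ of least weight, taking it common to both edges if possible. We will write $\cS=B[s]$, where $s$ is a loop at $p_v$ which is free over $B$, and $p_vBp_v$ contains a self-adjoint element whose law has no atoms. In each of the three cases below it is clear that $v\in V_<$.

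\underline{Case 1}: Both edges meet $v$, and one of them, say $e_1$, is a loop. Let $s$ be this loop, and let $B$ be the algebra of $\Gamma$ with $e_1$ removed. The other end of $e_2$ has weight at least $\mu(v)$. So $e_2$ supplies a semicircular element or an atomless free Poisson element of $p_vBp_v$.

\underline{Case 2}: Both edges meet $v$, and neither is a loop. Stack them into an edge $c$ of type $(P_1\oplus P_2,p_v)$, where $\Tr(P_i)\geq\mu(v)$. Lemma \ref{lem:polar}(3) gives $c_0(V)[c]=A_1[s]$. Let $B$ be $A_1$ with the remaining edges adjoined. By Lemma \ref{lem:rules}(1), $s$ is free over $B$ and $\cS=B[s]$. The element $u^*P_1u\in p_vBp_v$ has the law of $fP_1f$ in the corner cut out by $f$. The projections $f$ and $P_1$ are free, so the only possible atoms are at $0$ and $1$, and their masses are $\max\{0,\Tr(f)-\Tr(P_i)\}$ for $i=1,2$ \cite{VDN92}. Both masses vanish.

\underline{Case 3}: Only one edge, say $e_1$, meets $v$. Its other end $w$ is the common vertex, so $\mu(w)>\mu(v)$. Apply Lemma \ref{lem:polar}(3) to the corresponding edge $c$ of type $(p_w,p_v)$, and define $B$ as in Case 2. Let $y=p_wy$ be the element attached to $e_2$. It is free over $A_1$. If it is a loop, then $u^*yu\in p_vBp_v$ is semicircular. Otherwise $u^*y$ is an edge of type $(p_v,p_x)$, free over $A_1$, with $\mu(x)\geq\mu(v)$. Then $u^*yy^*u$ has no atoms by Lemma \ref{lem:polar}(1).

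In all cases, Lemma \ref{lem:rules} gives $p_v\cS p_v=p_vBp_v*C^*(p_v,s)$. If a self-adjoint element $z$ has a continuous distribution function $\Phi$, then $\exp(2\pi i\Phi(z))$ is a Haar unitary. So Theorem \ref{thm:Shl} applies.
\end{proof}

The second step removes the vertices in $V_\geq$. It is a free version of Bartlett's triangular decomposition of a Wishart matrix.

\begin{lem}\label{lem:remove}
Let $e=\sum_{v\in V_<}p_v$. Then $e\cS e=c_0(V_<)[\cF]$ for a system $\cF$ which is free over $c_0(V_<)$.
\end{lem}

\begin{proof}
Enumerate the edges and loops as $c_1,c_2,\dots$, with $c_i=p_\gamma c_i$ whenever $c_i$ meets $\gamma\in V_\geq$. Put $S_n=c_0(V)[c_1,\dots,c_n]$ and $T_n=eS_ne$. No edge has both ends in $V_\geq$. Therefore $T_n$ is generated by $c_0(V_<)$, the $c_i$ with both ends in $V_<$, and the products $c_i^*c_j$ of edges meeting the same vertex of $V_\geq$, where $i,j\leq n$. By Lemma \ref{lem:rules}(1), it suffices to show that $T_n$ is obtained from $T_{n-1}$ by adjoining a free system with endpoints in $\Mi(c_0(V_<))$.

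This is clear if $c_n$ has both ends in $V_<$. So let $c_n$ have type $(p_\gamma,p_v)$ with $\gamma\in V_\geq$. Stack the earlier edges at $\gamma$ into an edge $C$ of type $(p_\gamma,P)$. Then
$$
\Tr(P)+\mu(v)\leq N(\gamma)\leq\mu(\gamma).
$$
By Lemma \ref{lem:polar}(2), $C=u|C|$, where $u\in\Mi(S_{n-1})$ and $|C|$ is invertible in $P\Mi(T_{n-1})P$. (If there are no earlier edges, take $P=C=u=0$.) Over $S_{n-1}$, split $c_n$ into the edges
$$
b=u^*c_n\ \text{ of type }(P,p_v),\qquad a=(p_\gamma-uu^*)c_n\ \text{ of type }(p_\gamma-uu^*,p_v).
$$
Since $\Tr(p_\gamma-uu^*)\geq\mu(v)$, Lemma \ref{lem:polar}(1) gives a loop $s$ at $p_v$, free over $S_{n-1}[b]$, with $C^*(p_v,s)=C^*(p_v,a^*a)$. Thus $\{b,s\}$ is free over $S_{n-1}$, and hence over $T_{n-1}$. The identities $C^*c_n=|C|b$ and $c_n^*c_n=b^*b+a^*a$ show that $T_n=T_{n-1}[b,s]$.
\end{proof}

We use primes for the objects attached to a second graph $(\Gamma',\mu')$.

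\begin{thm}\label{thm:ideal}
The ideal $I$ has strict comparison and is stably isomorphic to $c_0(V_<)^\sharp$. Every isomorphism $\varphi:\Z V'_<\to\Z V_<$ with $\mu\circ\varphi=\mu'$ is induced by a trace preserving isomorphism $I'\otimes\cK\to I\otimes\cK$.
\end{thm}

\begin{proof}
Let $p=p_v$ be as in Lemma \ref{lem:corner}. Since $I$ is simple, $p$ is full in $I$ and in its hereditary subalgebra $e\cS e$. By Lemmas \ref{lem:corner}, \ref{lem:sat} and \ref{lem:remove},
$$
pIp=p\cS p\cong p\cS p*Q_\infty\cong p(e\cS e)^\sharp p\cong p\,c_0(V_<)^\sharp p .
$$
With Theorem \ref{thm:Cu}(1), this proves the first statement.

We now have trace preserving stable isomorphisms of $I$ with $c_0(V_<)^\sharp$ and of $I'$ with $c_0(V'_<)^\sharp$. They turn $\varphi$ into a trace preserving isomorphism $\psi$ between the $K_0$-groups of the two saturated algebras. These groups are $\Z V'_<$ and $\Z V_<$ by Theorem \ref{thm:Har}. Theorem \ref{thm:basis}, applied to the basis $\psi(V'_<)$, lifts $\psi$.
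\end{proof}

\begin{cor}\label{cor:soft}
Let $E_1$ and $E_2$ be nonzero countably generated Hilbert $I$-modules of the same finite rank. If neither $\cK(E_1)$ nor $\cK(E_2)$ is unital, then $E_1\cong E_2$.
\end{cor}

\begin{proof}
Write $E_i\cong\overline{a_i\ell^2(I)}$. Then $0$ is a limit point of the spectrum of $a_1$, so $d((a_1-\epsilon)_+)<d(a_1)=d(a_2)$ for every $\epsilon>0$. Strict comparison gives $a_1\precsim a_2$. By symmetry the Cuntz classes agree, and Theorem \ref{thm:Cu}(2) applies.
\end{proof}

\section{Classification}\label{sec:class}

\subsection{The ordered $K_0$-group}

Let $\Vsp$ be the set of vertices $\gamma$ of finite degree with $\mu(\gamma)>N(\gamma)$, and let $\Ves=V_\geq\setminus\Vsp$. For a locally finite graph these sets are $V_>$ and $V_=$. For $\gamma\in V_\geq$ of finite degree, put
$$
t_\gamma=[p_\gamma]-\sum_wn_{\gamma,w}[p_w].
$$
Let $z$ be the central support of $I$ in the von Neumann algebra generated by $\cS$. The trace $\nu=\Tr(z\,\cdot\,)$ defines a homomorphism $\nu:\Z V\to\R$. For a projection $q\in M_n(\cS)$, the number $\nu(q)$ is the rank of the Hilbert $I$-module $qI^n$.

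\begin{lem}\label{lem:split}
We have $\nu(p_v)=\min\{\mu(v),N(v)\}$ for all $v$. There is a decomposition
$$
\cS=\cI\oplus\bigoplus_{\gamma\in\Vsp}\C r_\gamma,\qquad r_\gamma\leq p_\gamma,\quad p_\gamma-r_\gamma\in I,\quad[r_\gamma]=t_\gamma,
$$
in which $I$ is an essential ideal of $\cI$ and $\cI/I=c_0(\Ves)$. For $\gamma\in\Ves$, the algebra $p_\gamma Ip_\gamma$ is not unital.
\end{lem}

\begin{proof}
For $v\in V_<$ we have $p_v\in I$, so $\nu(p_v)=\mu(v)$. Let $\gamma\in V_\geq$, and stack the first $n$ edges at $\gamma$ into an edge $C_n$ of type $(p_\gamma,P_n)$. Since $I$ is the closed span of the words of positive length, $p_\gamma Ip_\gamma$ is the hereditary subalgebra generated by the elements $C_nC_n^*$. By Lemma \ref{lem:polar}(1), their support projections $f_n$ have trace $\Tr(P_n)$. They increase with $n$, so $\nu(p_\gamma)=N(\gamma)$.

If $\gamma\in\Vsp$, the last $f_n$ lies in $I$ and is equivalent to $P_n$, by Lemma \ref{lem:polar}(2). The projection $r_\gamma=p_\gamma-f_n$ annihilates every edge, so $\C r_\gamma$ is a direct summand of $\cS$. Let $\cI$ be the complement of all these summands.

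If $\gamma\in\Ves$ has infinite degree, the $f_n$ form a strictly increasing approximate unit of projections for $p_\gamma Ip_\gamma$. If it has finite degree, a unit for $p_\gamma Ip_\gamma$ would have trace $N(\gamma)=\mu(\gamma)$, and so would equal $p_\gamma\notin I$. In both cases $p_\gamma Ip_\gamma$ is not unital.

The annihilator of $I$ in $\cI$ embeds as an ideal in $c_0(\Ves)$. If it were nonzero, it would contain a projection $r$ with $p_\gamma-r\in I$ for some $\gamma\in\Ves$. Then $r\leq p_\gamma$, and $p_\gamma-r$ would be a unit for $p_\gamma Ip_\gamma$. So $I$ is essential in $\cI$.
\end{proof}

\begin{lem}\label{lem:order}
A class $x=\sum x_v[p_v]\in K_0(\cS)$ is positive if and only if $x_\gamma\geq0$ for all $\gamma\in V_\geq$, and either $\nu(x)>0$ or $x$ is in the span of $\{t_\gamma:\gamma\in\Vsp\}$. It lies in the scale if and only if $0\leq x\leq\sum_{v\in F}[p_v]$ for some finite set $F$.
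\end{lem}

\begin{proof}
By Lemma \ref{lem:split}, it suffices for the first statement to consider a nonzero class $x$ in $K_0(\cI)=\Z(V_<\cup\Ves)$. If $x=[q]$, then $x_\gamma$ is the rank of the image of $q$ at $\gamma\in\Ves$, and $\nu(q)>0$ because $I$ is essential.

Conversely, suppose that $x_\gamma\geq0$ on $\Ves$ and $\nu(x)>0$. Then $x=[P]-[Q]$ with $P\in\Mi(\cI)$, $Q\in\Mi(I)$ and $\Tr(Q)<\nu(P)$. By strict comparison, $Q$ is equivalent to a projection in $P\Mi(I)P$. So $x$ is positive.

The statement about the scale holds because the finite sums of the $p_v$ form an approximate unit, and stable rank one gives cancellation of projections.
\end{proof}

\subsection{Lifting isomorphisms}

\begin{thm}\label{thm:lift}
Let $\varphi:K_0(\cS')\to K_0(\cS)$ be an isomorphism of ordered groups.
\be
\item If $\varphi(\Z V'_<)=\Z V_<$, then $\cS'$ and $\cS$ are stably isomorphic.
\item If $\varphi$ carries the scale onto the scale, then it is induced by a $*$-isomorphism $\cS'\to\cS$.
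\ee
\end{thm}

\begin{proof}
\underline{Step 1}: The hypothesis of (2) implies that of (1). By Lemma \ref{lem:order}, an order ideal which contains a positive class $x$ with $\nu(x)>0$ contains $\Z V_<$. So the minimal nonzero order ideals of $K_0(\cS)$ are $\Z V_<$ and the groups $\Z[r_\gamma]$, $\gamma\in\Vsp$. Each $\Z[r_\gamma]$ contains exactly one nonzero element of the scale. If there is some $\gamma\in\Vsp$, then $\Z V_<$ contains at least two, namely $[p_v]$ and $[p_v]+[p_\gamma-r_\gamma]$ for any $v\in V_<$. If there is none, $\Z V_<$ is the only minimal order ideal. So the scaled ordered group singles out $\Z V_<$.

\underline{Step 2}: We assume the hypothesis of (1) and match the remaining data. The map $\varphi$ takes the classes $[r'_\gamma]$ bijectively to the classes $[r_\gamma]$. It takes $K_0(\cI')$ onto $K_0(\cI)$, since the latter is the largest order ideal containing no $[r_\gamma]$. It is therefore enough to treat $\cI'$ and $\cI$. The induced order isomorphism $\Z\Ves'\to\Z\Ves$ of the quotients comes from a bijection $\sigma:\Ves'\to\Ves$.

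For nonzero positive classes $x\in K_0(\cI)$ and $y\in\Z V_<$, Lemma \ref{lem:order} gives
$$
\nu(x)/\nu(y)=\sup\{l/n:\ l,n\geq1,\ nx-ly\geq0\}.
$$
So $\nu\circ\varphi$ is a positive multiple of $\nu'$. After rescaling $\mu'$, we have $\nu\circ\varphi=\nu'$. Theorem \ref{thm:ideal} now provides a trace preserving isomorphism $\theta:I'\otimes\cK\to I\otimes\cK$ which induces $\varphi$ on $\Z V'_<$.

\underline{Step 3}: We show that $\cI'$ is Morita equivalent to $\cI$. Let $X=\theta(I'\otimes e_{11})\ell^2(I)$, a Hilbert $I$-module with $\cK(X)=I'$. Since $I'$ is essential in $\cI'$, the algebra $\cI'$ acts faithfully on $X$. Let $e_v$ be the component of $p'_v$ in $\cI'$, for $v\in V'$. Then $X=\bigoplus_ve_vX$, and $\cI'$ is generated by $\cK(X)$ and the projections $e_v$.

Choose projections $q_v\in M_{n_v}(\cI)$ with $[q_v]=\varphi([e_v])$, and put
$$
Y=\bigoplus_{v\in V'}q_v\cI^{n_v},\qquad YI=\bigoplus_{v\in V'}q_vI^{n_v}.
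$$
The image of $q_v$ over $\cI/I=c_0(\Ves)$ is a rank one projection at $\sigma(v)$ if $v\in\Ves'$, and is zero otherwise. It follows that $Y$ is a full Hilbert $\cI$-module, and that $\cK(Y)$ is generated by $\cK(YI)$ and the projections onto the summands. It acts faithfully on $YI$, because $I$ is essential in $\cI$.

We claim that $e_vX\cong q_vI^{n_v}$ for every $v$. If $v\notin\Ves'$, both modules come from projections in $I\otimes\cK$ with the same class in $K_0(I)$, and cancellation applies. If $v\in\Ves'$, both have the finite rank $\nu'(e_v)=\nu(q_v)$. The algebra $\cK(e_vX)=e_vI'e_v$ is not unital by Lemma \ref{lem:split}. Neither is $q_vM_{n_v}(I)q_v$: its unit would equal $q_v$ since $I$ is essential, whereas $q_v\notin M_{n_v}(I)$. Corollary \ref{cor:soft} proves the claim.

The direct sum of these isomorphisms is a unitary $X\to YI$. It conjugates $\cK(X)$ onto $\cK(YI)$, and $e_v$ to the projection onto the summand indexed by $v$. So it conjugates $\cI'$ onto $\cK(Y)$. This proves (1).

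\underline{Step 4}: Suppose that $\varphi$ preserves the scales. As Hilbert $\cI$-modules, $Y$ is the direct sum of the modules given by the $q_v$, and $\cI$ is the direct sum of those given by the components of the $p_v$. The class of each finite partial sum of either one is dominated by the class of a finite partial sum of the other. By cancellation, $Y$ and $\cI$ have the same Cuntz class. They are isomorphic by Theorem \ref{thm:Cu}(2). Thus $\cI'\cong\cK(Y)\cong\cI$, and this isomorphism sends $e_v$ to a projection of class $[q_v]$. The classes $[e_v]$ generate $K_0(\cI')$, so the isomorphism induces $\varphi$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:A} and \ref{thm:B}]
Theorem \ref{thm:A} is Theorem \ref{thm:lift}(2). The first statement of Theorem \ref{thm:B} is part of Theorem \ref{thm:ideal}. If $V_\geq$ is empty, take $\Gamma'=\Gamma_V$ and $\varphi=\mathrm{id}$, which is an order isomorphism by Lemma \ref{lem:order}. In Step 3 we may choose $q_v=p_v$, so that $Y=\cS$. The resulting isomorphism fixes every $p_v$. It preserves the trace because $\theta$ does, and unitaries between Hilbert modules preserve the induced traces. If $V$ is finite, then $\cS(\Gamma_V,\mu)=(\C^V)^\sharp\cong(\C^V,\mu)*Q_\infty$ by Lemma \ref{lem:sat}(2).
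\end{proof}

\section{Applications}\label{sec:app}

\subsection{An application to locally finite graphs}

We first classify the possible pairs $(\Z V_<,\mu)$. The second half of the proof is Schanuel's trick.

\begin{lem}\label{lem:lattice}
Let $\tau:G\to H$ and $\tau':G'\to H$ be surjections from countable free abelian groups onto a subgroup $H$ of $\R$, whose kernels have the same rank $k$. There is an isomorphism $\varphi:G'\to G$ with $\tau\circ\varphi=\tau'$. If $H$ is a ring, and $u\in G$ and $u'\in G'$ are members of bases with $\tau(u)=\tau'(u')=1$, then we can arrange that $\varphi(u')=u$.
\end{lem}

\begin{proof}
Suppose that $k$ is finite. Then $\ker\tau$ is a pure subgroup of a finitely generated direct summand of $G$, so it is itself a direct summand. Thus $H$ is free and $G\cong\Z^k\oplus H\cong G'$, compatibly with the two maps. If $H$ is a ring containing $1$, then $1/n\notin H$ for $n\geq2$, since $\Z[1/n]$ is not free. So $1$ belongs to a basis of $H$, and the splittings can be chosen to send $1$ to $u$ and $u'$.

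Suppose that $k$ is infinite. Write $G=L\oplus G_1$ and $G'=L\oplus G'_1$, where $L=\Z u=\Z u'$ in the second statement and $L=0$ in the first. Fix a basis of $G_1$. The span of any cofinite subset of it meets $\ker\tau$ nontrivially, so $\ker\tau$ contains infinitely many primitive vectors of $G_1$ with disjoint supports. They span a direct summand of infinite rank. Hence $(G,\tau)\cong(G\oplus G'_1,\tau\oplus0)$ by an isomorphism fixing $L$.

Choose a homomorphism $g:G'_1\to G$ with $\tau\circ g=\tau'$. The automorphism $(x,y)\mapsto(x+g(y),y)$ turns $\tau\oplus0$ into $\tau\oplus\tau'$, and fixes $L$. So $(G,\tau)$ is isomorphic to $L\oplus G_1\oplus G'_1$ with the sum of the given maps. By symmetry, so is $(G',\tau')$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:C}]
By Lemma \ref{lem:split}, the minimal ideals of $\cS$ are $I$, which is not elementary, and $|V_>|$ copies of $\C$. The quotient by their sum is $c_0(V_=)$. A stable isomorphism therefore preserves $|V_>|$ and $|V_=|$, and restricts to the ideals $I$. On $K_0(I)$ it multiplies $\mu$ by some $\lambda>0$, as in Step 2 above. Also, $m$ is the supremum of $\nu$ on the scale. So the conditions are necessary.

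For the converse, rescale so that $\lambda=1$. We have
$$
K_0(\cS)=\Z V_<\oplus\bigoplus_{\gamma\in V_\geq}\Z t_\gamma,\qquad\nu(t_\gamma)=0 .
$$
Take the isomorphism $\Z V'_<\to\Z V_<$ of Lemma \ref{lem:lattice}, and extend it to $\varphi$ by bijections $V'_>\to V_>$ and $V'_=\to V_=$ between the classes $t_\gamma$. This is an order isomorphism by Lemma \ref{lem:order}, so Theorem \ref{thm:lift}(1) proves (1).

Now let $m=m'$. Note that $|V|=|V'|$, since these are the ranks of the $K_0$-groups. If $V$ is infinite, Lemma \ref{lem:order} shows that the scale is
$$
\{x\geq0:\ \nu(x)<m,\ x_\gamma\leq1\text{ for all }\gamma\in V_\geq\},
$$
so $\varphi$ preserves it. If $V$ is finite and $\gamma\in V_=$, then $y=[1]-\varphi([1'])$ lies in $\Z V_<$ and has $\mu(y)=0$. Compose $\varphi$ with the order automorphism which sends $t_\gamma$ to $t_\gamma+y$ and fixes the other summands. The result preserves the class of the unit, and hence the scale. In both cases Theorem \ref{thm:A} applies.
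\end{proof}

\begin{rem}\label{rem:unit}
If $V$ is finite and $V_=$ is empty, then $I$ is unital and
$$
[1_I]=\sum_{v\in V_<}\Big(1+\sum_{\gamma\in V_>}n_{\gamma,v}\Big)[p_v].
$$
For two such graphs, Theorem \ref{thm:A} says that $\cS'\cong\cS$ if and only if $|V'_>|=|V_>|$ and some isomorphism $\Z V'_<\to\Z V_<$ takes $[1_{I'}]$ to $[1_I]$ and preserves the weights up to a positive constant. This is finer than the data in Theorem \ref{thm:C}. For example, take two adjacent vertices with a loop at each, and weights $t$ and $1-t$. The algebras for $t$ and $t'$ are isomorphic exactly when $t'\in\{t,1-t\}$. Yet $t=1/5$ and $t=2/5$ give the same $H$, $k$ and $m$.
\end{rem}

\subsection{An application to planar algebras}

Let $\Gamma$ be the principal graph of $\cP_\bullet$, weighted by the quantum dimensions, with root $\star$ of weight $1$. The algebra $\cB(\cP_\bullet)$ is the C$^*$-completion of the graded algebra $\mathrm{Gr}_0(\cP_\bullet)$ of \cite{GJS10}. By \cite{HP14} (see \cite[Theorem 4.4]{Har17}),
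$$
\cB(\cP_\bullet)\cong p_\star\cS(\Gamma,\mu)p_\star .
$$
Here $N(v)=\delta\mu(v)$ with $\delta>1$, so $\Gamma$ has at least two edges and $V=V_<$. The fusion rules express a product of two weights as a sum of weights; for two odd vertices in the shaded case, one first conjugates one of them. So $H=R(\cP_\bullet)$ is a ring containing $1$, and $k=k(\cP_\bullet)$.

\begin{proof}[Proof of Theorem \ref{thm:D}]
If the algebras are stably isomorphic, Theorem \ref{thm:C} gives $k=k'$ and $H=\lambda H'$. Taking the additive span of the products of two elements on each side gives $H=\lambda^2H'$. Hence $H'=\lambda H'=H$.

Conversely, suppose that $H=H'$ and $k=k'$. Lemma \ref{lem:lattice} gives a weight preserving isomorphism $\Z V'\to\Z V$ which takes $[p'_\star]$ to $[p_\star]$. By Theorem \ref{thm:ideal} it is induced by a stable isomorphism. By cancellation, the image of $p'_\star$ is equivalent to $p_\star$, so the two corners are isomorphic.
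\end{proof}

\begin{cor}
\mbox{}
\be
\item Two finite depth planar algebras have isomorphic GJS C$^*$-algebras if and only if they have the same ring $R$ and their principal graphs have the same number of vertices.
\item For $\delta,\delta'\geq2$, the Temperley--Lieb planar algebras with these loop parameters have isomorphic GJS C$^*$-algebras if and only if $\Z[\delta]=\Z[\delta']$.
\ee
\end{cor}

\begin{proof}
In finite depth, $k=|V|-\operatorname{rank}R$. For Temperley--Lieb with $\delta\geq2$, the weights are the values at $\delta$ of a sequence of monic integer polynomials, one of each degree. So $R=\Z[\delta]$. Moreover $k=0$ if $\delta$ is transcendental and $k=\infty$ if it is algebraic, so $R$ determines $k$.
\end{proof}

\end{document}
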